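\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title[Rank stability of commuting matrices]{Commutation is stable in the rank metric for two matrices but not for three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two matrices over an arbitrary field which almost commute in the rank metric are close to two commuting matrices, with a polynomial bound, and that over every field this fails for three matrices. For tuples of unitary or self-adjoint matrices we obtain a polynomial bound in the theorem of Elek and Grabowski, with the optimal exponent $1/2$ for pairs. We also show that the nearby commuting matrices cannot always be chosen unitary or self-adjoint.
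\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Must almost commuting matrices be close to commuting ones? The answer depends on the metric, on the type of the matrices, and on their number. In the operator norm it is positive for two self-adjoint contractions (Lin \cite{Lin}), and negative for two unitaries (Voiculescu \cite{Voi}) and for three self-adjoint contractions (Davidson \cite{Dav}). For permutations with the Hamming distance it is always positive (Arzhantseva and P\u aunescu \cite{AP}), with a polynomial rate (Becker and Mosheiff \cite{BM}).

Our subject is the rank metric. Let $\rk$ denote the usual, unnormalised rank. A tuple $(A_1,\dots,A_n)$ of $d\times d$ matrices is \emph{$\delta$-commuting} if $\rk[A_i,A_j]\le\delta d$ for all $i,j$. Its \emph{distance} from $(B_1,\dots,B_n)$ is $\frac1d\max_i\rk(A_i-B_i)$.

Elek and Grabowski \cite{EG} proved that if every $A_i$ is unitary or self-adjoint, then the distance from a $\delta$-commuting tuple to the commuting tuples tends to $0$ with $\delta$, uniformly in $d$. They gave no rate. They asked for a counterexample among arbitrary invertible matrices, and whether the commuting matrices can be chosen of the same type as the given ones \cite[Remark 2]{EG}. Bauer, Blachar and Greenfeld \cite{BBG} developed a theory of rank-stability for algebras and proved that finite-dimensional algebras are rank-stable. They recorded the unrestricted problem for $\Z^n$ as open. Bachner's work on weak stability \cite{Bac} covers, over any field, the tuples on which every non-zero polynomial of bounded degree has almost full rank.

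We solve the unrestricted problem for all $n$ and all fields. For pairs no hypothesis is needed.

\begin{theorem}\label{pairs}
There are absolute constants $C,c>0$ such that, over any field, every $\delta$-commuting pair of matrices is within distance $C\delta^c$ of a commuting pair. If the given matrices are invertible, the commuting ones can be chosen invertible.
\end{theorem}

\begin{theorem}\label{triples}
There are absolute constants $C,c>0$ such that, over any field and for infinitely many $d$, some $Cd^{-1/2}$-commuting triple $(A_1,A_2,A_3)$ of invertible $d\times d$ matrices satisfies
$$\max_i\rk(A_i-B_i)\ge cd$$
for every commuting triple $(B_1,B_2,B_3)$. This holds even if the $B_i$ may have a different size, the smaller matrices being padded with zeros.
\end{theorem}

Appending identity matrices to the triple, we obtain the following.

\begin{corollary}
Over any field $k$, the algebra $k[x_1,\dots,x_n]$ is rank-stable in the sense of \cite{BBG} if and only if $n\le2$. The same holds for the group $\Z^n$.
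\end{corollary}

Under the hypothesis of \cite{EG} we get a polynomial rate for every $n$, and the optimal rate for $n=2$.

\begin{theorem}\label{rates}
Let $\kappa=2$ if $n=2$, and $\kappa=n(n+1)$ if $n\ge3$. Every $\delta$-commuting $n$-tuple of complex matrices, each unitary or self-adjoint, is within distance $C_n\delta^{1/\kappa}$ of a simultaneously diagonalisable tuple. For $n=2$ the exponent $1/2$ cannot be increased, even if the nearby pair is only required to commute.
\end{theorem}

The question about preserving the type has a negative answer.

\begin{theorem}\label{type}
For every $d$ there is a pair of self-adjoint $d\times d$ matrices whose commutator has rank at most $2$ and whose distance from every commuting self-adjoint pair is at least $\frac{d-1}{4d}$. The same holds for unitary matrices, with the bound $\frac{d-1}{8d}$.
\end{theorem}

Taking real and imaginary parts, we see that a matrix $N$ with $\rk[N,N^*]\le2$ can be at distance at least $\frac{d-1}{8d}$ from all normal matrices. This answers a question of Glebsky and Rivera \cite[Section 5]{GR}.

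\begin{remark}
We have not optimised the exponent in Theorem~\ref{pairs}. It is at most $1/2$ by Theorem~\ref{rates}, and we do not know whether $1/2$ is attained. Nor do we know the best exponent in Theorem~\ref{rates} for $n\ge3$. Elek and Grabowski expected their theorem to extend to normal invertible matrices. Theorem~\ref{pairs} confirms this for pairs, but our results do not decide it for longer tuples.
\end{remark}

\section{The strategy of the proofs}

For Theorem~\ref{pairs} we view a pair $(A,B)$ as an approximate module over $k[x,y]$, and take it apart according to the dimension of its support.

The part on which all polynomials of low degree are almost injective can be tiled by squares of monomials, as in \cite{Bac}. We tile it with covectors. This shows that it splits off, without any use of an inner product.

On what remains, some polynomial $F$ almost vanishes. Here we look for a long stretch on which $A$ and $B$ act as $x$ and $y$ do on $k[x,y]/(f)$, for a divisor $f$ of $F$. We cut a piece out of the middle, close it into a cycle, and join the two loose ends (Lemma~\ref{surgery}). This is the main step. It leaves the matrices $[A,B]$ and $F(A,B)$ exactly as they were, so it can be repeated as often as we like. When no stretch is left, a polynomial in $x$ alone almost vanishes too, and then most vectors generate subspaces on which $A$ and $B$ commute (Lemma~\ref{nowindow}).

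In three variables a curve can be thickened in two directions, which leaves room for an expander. This gives Theorem~\ref{triples}.

For Theorem~\ref{rates} we use the regular ballspaces of \cite{EG}. We require them to be linearly independent rather than orthogonal. The dimension left uncovered by ballspaces of radius $s$ is then bounded in terms of $s$ and the commutator ranks alone, whatever was chosen earlier (Lemma~\ref{newball}), and we can sum over dyadic radii.

\subsection*{Definitions}
Let $A_1,\dots,A_n$ act on a $d$-dimensional space $V$ over a field $k$, and let $r\ge1$ be an upper bound for all $\rk[A_i,A_j]$. Usually $R$ denotes $k[x_1,\dots,x_n]$, and the \emph{letters} are the $x_i$. In the \emph{invertible case}, needed only for the second sentence of Theorem~\ref{pairs}, all tuples are required to consist of invertible matrices, $R$ is the ring of Laurent polynomials, and the letters are the $x_i^{\pm1}$.

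The degree of a monomial is the sum of the absolute values of its exponents, and $R_s$ is the span of the monomials of degree at most $s$. An \emph{expression} is a linear combination of words in the letters. It represents an element of $R$, and it acts on $V$. For $p\in R$ let $\hat p=p(A_1,\dots,A_n)$, with the variables in each monomial written in increasing order. For $v\in V$ and $\psi\in V^*$ we abbreviate $\hat pv$ and $\psi\circ\hat p$ to $pv$ and $\psi p$.

Let $G_s\subset V$ be the space of vectors on which any two expressions of degree at most $s$ representing the same element of $R$ agree. Define $G_s^*\subset V^*$ in the same way. An expression of degree $t$ maps $G_{s+t}$ into $G_s$.

\section{Algebraic preliminaries}

\begin{lemma}\label{good}
For $s\ge1$ the spaces $G_s$ and $G_s^*$ have codimension $O_n(rs^n)$.
\end{lemma}

\begin{proof}
Consider the matrices $[\hat a,\hat b]\hat\mu$, where $a,b$ are letters and $\mu$ is a monomial of degree at most $s-2$. There are $O_n(s^n)$ of them, each of rank at most $r$. Let $v$ be killed by all of them. We show by induction on the length that a word of length at most $s$ acts on $v$ as its ordered monomial does. If the word is $w_1abw_2$, then $w_2v=\hat\mu v$ by induction, so $a$ and $b$ may be interchanged. Hence the word can be sorted, and $v\in G_s$. For $G_s^*$ take transposes.
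\end{proof}

The next lemma goes back to Amitsur \cite{Am}. In this form it is due to Bre\v sar and \v Semrl \cite{BS} and to Meshulam and \v Semrl \cite{MS}. Its use for tiling is due to Bachner \cite{Bac}.

\begin{lemma}\label{lld}
Let $P\times K\to W$, $(p,v)\mapsto pv$, be a bilinear map of finite-dimensional spaces. If every $v\in K$ is killed by a non-zero element of $P$, then $\dim pK<\dim P$ for some non-zero $p\in P$.
\end{lemma}

\begin{proof}
If $k$ is finite and the conclusion fails, then each non-zero $p$ kills at most $|K|/|P|$ vectors, so the kernels do not cover $K$.

If $k$ is infinite, choose $v$ with $\dim Pv$ maximal, a basis $p_1v,\dots,p_jv$ of $Pv$, and $p\ne0$ with $pv=0$. Then $j<\dim P$, and we claim that $pK\subset Pv$. If $pu\notin Pv$, the vectors $pu$, $p_1(v+\lambda u),\dots,p_j(v+\lambda u)$ are independent for $\lambda=0$, hence for some $\lambda\ne0$. They then all lie in $P(v+\lambda u)$, contradicting the choice of $v$.
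\end{proof}

We use Koll\'ar's effective Nullstellensatz \cite[Corollary 1.7]{Kol} in the following form. Koll\'ar excludes generators of degree $2$, but a quadric $f$ can be replaced by the cubics $x_1f$ and $(1-x_1)f$.

\begin{theorem}\label{kollar}
Let $n\ge2$, and let $p,f_1,\dots,f_l\in\C[x_1,\dots,x_n]$ have degree at most $s$. If $p$ vanishes at all common zeros of the $f_i$, then $p^m=\sum g_if_i$ with $m\le(s+2)^n$ and $\deg(g_if_i)\le(s+1)(s+2)^n$. \qed
\end{theorem}

Now let $n=2$, and call the variables $x,y$. Put $S=k[x]$, or $S=k[x^{\pm1}]$ in the invertible case. We call $f\in R$ \emph{monic} if
$$f=y^m+c_{m-1}y^{m-1}+\dots+c_0,\qquad c_j\in S,$$
where in the invertible case we also require $c_0$ to be a unit of $S$. The element $1$ counts as monic.

\begin{lemma}\label{degrees}
\begin{enumerate}
\item If $q=fq'\ne0$, then $\deg q'\le\deg q+\deg f$.
\item A monic $F$ is a product of at most $\deg F$ monic primes, and its monic divisors have degree at most $\deg F$.
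\item If $p$ is a monic prime, $q\notin(p)$, and $p,q\in R_s$, then $\alpha p+\beta q\in S\setminus\{0\}$ for some $\alpha,\beta\in R$ of degree $O(s^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Newton polygon of a product is the sum of the Newton polygons of the factors. This gives (1). The highest and lowest coefficients with respect to $y$ are multiplicative, so the factors of $F$ are monic up to units. If $F=fh$ with $f,h$ monic, the Newton polygon of $F$ contains that of $f$ shifted by $(0,\deg_yh)$. This gives (2). For (3), clear the negative powers of $y$ in $q$ and take the resultant with respect to $y$. It is non-zero by Gauss's lemma, and the coefficients of the cofactors are minors of the Sylvester matrix.
\end{proof}

\section{Proof of Theorem~\ref{pairs}}

We treat the two cases together. For a pair $(A,B)$ on $V$, let $\Delta(V)$ be the minimum of $\max(\rk(A-A'),\rk(B-B'))$ over all commuting pairs $(A',B')$ on $V$.

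Fix an integer $e\ge2$, and put $b=2e$ and $\ell=8e^2$. Let $f$ be monic, with $\deg f\le e$ and $m=\deg_yf\ge1$. The module
$$M=R[x^{-1}]/(f)$$
contains $R/(f)$ and has the basis $x^iy^j$, where $i\in\Z$ and $0\le j<m$. For $I\subset\Z$ let $M_I$ be the span of the basis elements with $i\in I$, and let $\Pi_I$ be the coordinate projection onto $M_I$. Every letter maps $M_{\{i\}}$ into $M_{[i-b,i+b]}$. For $y^{-1}$ this uses that $c_0$ is a unit. Let $\lambda\colon M\to k$ be the coefficient of $x^{3\ell}y^{m-1}$.

Put
$$K_f=\{v\in G_{8\ell}:fv=0\},\qquad K'_f=\{\psi\in G^*_{8\ell}:\psi f=0\}.$$
By Lemma~\ref{degrees}(1), both spaces are killed by all of $R_{7\ell}\cap(f)$.

\begin{definition}
An \emph{$f$-window} consists of $v\in K_f$ and $\psi\in K'_f$ such that $\psi(qv)=\lambda(q)$ for all $q\in R_{7\ell}$.
\end{definition}

\begin{lemma}\label{surgery}
Let $F\in R_e$ be a multiple of $f$, and suppose that there is an $f$-window. Then there are a pair $(A',B')$ on $V$ and a decomposition $V=V_1\oplus V_2$, invariant under this pair, such that
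\begin{enumerate}
\item $V_1\ne0$, and $A'$ and $B'$ commute on $V_1$;
\item $A-A'$ and $B-B'$ have rank at most $(\dim V_1)/e$;
\item $[A',B']=[A,B]$ and $F(A',B')=F(A,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first use the window $(v,\psi)$ to place a stretch of $M$ inside $V$. For $0\le j<m$ put
$$f_j=y^{m-1-j}+c_{m-1}y^{m-2-j}+\dots+c_{j+1}.$$
For $0\le j'<m$, the coefficient of $y^{m-1}$ in the remainder of $y^{j'}f_j$ modulo $f$ is $\delta_{jj'}$. This is clear if $j'\le j$, and for $j'>j$ it follows from $y^{j+1}f_j\equiv-(c_jy^j+\dots+c_0)$. So the elements $(x^iy^j)^\vee:=x^{3\ell-i}f_j$ form a basis of $M$, and $\lambda(\mu^\vee\nu)=\delta_{\mu\nu}$ for all basis monomials $\mu,\nu$. Consequently, if $(a_{\mu\nu})$ is the matrix of a letter $a$, then in $M$ we have
\begin{equation}\label{dual}
a\nu=\sum_\mu a_{\mu\nu}\mu,\qquad \mu^\vee a=\sum_\nu a_{\mu\nu}\nu^\vee.
\end{equation}

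Define $\iota\colon M\to V$ by $\iota(\nu)=\nu v$ for the basis monomials of $M_{[0,3\ell)}$, and by $0$ on the others. Define $\pi\colon V\to M$ by $\pi(u)=\sum_\mu\psi(\mu^\vee u)\mu$, summing over the basis monomials of $M_{[0,3\ell)}$. All the elements $\nu$ and $\mu^\vee$ used here lie in $R_{3\ell+e}$. With $I=[b,3\ell-b)$, the definition of a window and \eqref{dual} give
\begin{equation}\label{inter}
\pi\iota=\Pi_{[0,3\ell)},\qquad \hat a\,\iota\,\Pi_I=\iota\,a\,\Pi_I,\qquad \Pi_I\,\pi\,\hat a=\Pi_I\,a\,\pi.
\end{equation}

Next we put a second $R/(f)$-module structure on the vector space $M$. Let $L=[\ell,2\ell)$. Identify $M_L$ with $M/(x^\ell-1)M$ by the quotient map. Identify $M_{\Z\setminus L}$ with $M$ by the identity on $M_{(-\infty,\ell)}$ and by multiplication with $x^{-\ell}$ on $M_{[2\ell,\infty)}$. Let $\tilde a$ be the resulting action of a letter $a$ on $M=M_L\oplus M_{\Z\setminus L}$, and put $E_a=\tilde a-a$.

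The operator $E_a$ vanishes on $M_{\{i\}}$ unless $i\in[\ell-b,\ell+b)\cup[2\ell-b,2\ell+b)$. For these $i$, both $a$ and $\tilde a$ map $M_{\{i\}}$ into $M_J$, where $J=[\ell-2b,2\ell+2b)$. Therefore
$$\rk E_a\le4bm=\ell m/e,\qquad E_a=\Pi_JE_a\Pi_J.$$

Now put $a'=\hat a+\iota E_a\pi$. We claim that for any letters $a_1,\dots,a_h$ with $h\le e$,
\begin{equation}\label{words}
a_1'\cdots a_h'-\hat a_1\cdots\hat a_h=\iota\,(\tilde a_1\cdots\tilde a_h-a_1\cdots a_h)\,\pi.
\end{equation}
Expand the left side. It is a sum of terms $w_0\,\iota E\pi\,w_1\cdots\iota E\pi\,w_j$ with $j\ge1$, where each $E$ is one of the $E_a$ and each $w_i$ is a word acting on $V$. The $eb$-neighbourhood of $J$ lies in $I$, because $\ell\ge(e+3)b$. So \eqref{inter} gives
$$w\iota\Pi_J=\iota w\Pi_J,\qquad \Pi_J\pi w=\Pi_Jw\pi,\qquad \Pi_J\pi\iota=\Pi_J$$
for all words $w$ of length at most $e$. Each term thus equals $\iota\,w_0Ew_1\cdots Ew_j\,\pi$, with the words now acting on $M$. These are exactly the terms of the right side of \eqref{words}.

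By \eqref{words}, an expression of degree at most $e$ which represents $0$ in $R/(f)$ takes the same value on the $a'$ as on the $\hat a$. Put $A'=x'$ and $B'=y'$. In the invertible case, the expressions $xx^{-1}-1$ and $yy^{-1}-1$ show that $A'$ and $B'$ are invertible, with inverses $(x^{-1})'$ and $(y^{-1})'$. The expressions $xy-yx$ and $F$ then give (3).

Finally, let $V_1=\iota M_L$ and $V_2=\ker(\Pi_L\pi)$. By \eqref{inter} we have $V=V_1\oplus V_2$ and $\dim V_1=\ell m$, which gives (2). Since $\tilde a$ commutes with $\Pi_L$, we also get $a'\iota\Pi_L=\iota\Pi_L\tilde a$ and $\Pi_L\pi a'=\tilde a\Pi_L\pi$. So both summands are invariant, and (1) holds.
\end{proof}

Call a number \emph{moderate} if it is at most $e^C$, and \emph{negligible} if it is at most $e^Cr$. Here $C$ is an absolute constant which may change from one statement to the next. For subspaces $X,Y$ write $X\lesssim Y$ if the \emph{error} $\dim(X+Y)/Y$ is negligible. Applying a linear map does not increase the error, and along a chain of such inclusions the errors add. If $X\lesssim Y$ and $X\lesssim Y'$, then $X\lesssim Y\cap Y'$.

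By Lemma~\ref{good}, two expressions of moderate degree which represent the same element of $R$ differ by a matrix of negligible rank. In particular, $\hat q\ker\hat p\lesssim\ker\hat p$ and $\hat q\im\hat p\lesssim\im\hat p$ whenever $p$ and $q$ have moderate degree.

\begin{lemma}\label{nowindow}
Let $F\in R_e$ be monic with $\rk\hat F\le r$. If no monic divisor $f\ne1$ of $F$ has an $f$-window, then $\Delta(V)$ is negligible.
\end{lemma}

\begin{proof}
Let $p$ be a monic prime factor of $F$, and write $F=p^Nh$ with $p\nmid h$. Fix $1\le i\le N$, and put $f=p^i$ and $P=R_{7\ell}/(R_{7\ell}\cap(f))$. Consider the bilinear map
$$P\times K_f\to(K'_f)^*,\qquad(q,v)\mapsto\big(\psi\mapsto\psi(qv)\big).$$
If it were injective in $q$ for some $v$, then every functional on $P$ would have the form $q\mapsto\psi(qv)$ with $\psi\in K'_f$. Taking the functional $\lambda$, we would get a window. So by Lemma~\ref{lld} there is $q\in R_{7\ell}\setminus(f)$ such that the form $\psi(qv)$ has rank less than $\dim P$ on $K_f'\times K_f$. These two spaces have negligible codimension in $(\im\hat f)^\perp$ and $\ker\hat f$. Hence
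$$\hat q\ker\hat p^{\,i}\lesssim\im\hat p^{\,i}.$$

Write $q=p^jq_1$ with $j<i$ and $p\nmid q_1$. Lemma~\ref{degrees} gives $g_i=\alpha p+\beta q_1\in S\setminus\{0\}$, with $\alpha$ and $\beta$ of moderate degree. Since $g_ip^{i-1}=\alpha p^i+\beta p^{i-1-j}q$, we obtain
\begin{equation}\label{step}
\hat g_i\,\hat p^{\,i-1}\ker\hat p^{\,i}\lesssim\im\hat p^{\,i}.
\end{equation}
Let $Y_i=\ker\hat p\cap\im\hat p^{\,i}$. Then $Y_{i-1}=\hat p^{\,i-1}\ker\hat p^{\,i}$, so \eqref{step} and $\hat g_i\ker\hat p\lesssim\ker\hat p$ give $\hat g_iY_{i-1}\lesssim Y_i$.

We also have $\hat pY_N=0$, and $\hat hY_N\lesssim0$ because $\rk\hat F\le r$. Applying Lemma~\ref{degrees}(3) to $p$ and $h$, we find $g_{N+1}\in S\setminus\{0\}$ of moderate degree with $\hat g_{N+1}Y_N\lesssim0$. This chain has at most $e+1$ links, with uniform bounds. So $g_p=g_1\cdots g_{N+1}\in S\setminus\{0\}$ has moderate degree, and $\hat g_p\ker\hat p$ has negligible dimension.

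For every matrix $T$ we have
$$\rk(\hat g_pT)\le\rk(\hat pT)+\dim(\hat g_p\ker\hat p).$$
Replace the prime factors $p$ of $F$ by the corresponding $g_p$, one at a time. There are at most $e$ steps, all the products have moderate degree, and each step raises the rank by a negligible amount. We arrive at $g\in S\setminus\{0\}$ of moderate degree such that $\rk\hat g$ is negligible.

We finish as in the proof that finite-dimensional algebras are rank-stable \cite{BBG}. In the invertible case, multiply $g$ by a unit so that $g\in k[x]$ and $g(0)\ne0$. Let $Q$ be the span of the monomials $x^iy^j$ with $0\le i<\deg g$ and $0\le j<\deg_yF$. Division with remainder gives
$$xQ+yQ\subset Q+R_DF+R_Dg$$
for some moderate $D$. So there is a moderate $D'$ such that, for every $v\in G_{D'}\cap\ker\hat F\cap\ker\hat g$, the space $Qv$ contains $v$, is invariant under $A$ and $B$, and is killed by $[A,B]$. The sum of these spaces has negligible codimension. Keep $A$ and $B$ on this sum, and replace them by the identity on a complement.
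\end{proof}

\begin{proposition}\label{curve}
There is an absolute constant $C$ with the following property. If $e\ge2$, $F\in R_e$ is monic, and both $[A,B]$ and $F(A,B)$ have rank at most $r$, then $\Delta(V)\le d/e+e^Cr$.
\end{proposition}

\begin{proof}
Take $C$ from Lemma~\ref{nowindow}, and use induction on $d$ with $e$, $F$ and $r$ fixed. If there is no window, that lemma applies. Otherwise Lemma~\ref{surgery} gives $\Delta(V)\le(\dim V_1)/e+\Delta(V_2)$, where $V_2$ carries the restriction of $(A',B')$. By part (3) of that lemma, this pair satisfies the hypothesis with the same $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pairs}]
We may assume that $r=\rk[A,B]\ge1$. We will show that for every integer $t\ge2$,
\begin{equation}\label{goal}
\Delta(V)\le7d/t+t^Cr.
\end{equation}
The theorem follows on taking $t$ of order $(d/r)^{1/(C+1)}$. In this proof the words moderate and negligible refer to $t$ in place of $e$.

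Let $P$ be the span of the monomials $x^iy^j$ with $0\le i,j<t$. Start with $W=V$. As long as some non-zero $g\in P$ has $\dim\hat gW<\dim W-d/t$, replace $W$ by $\hat gW$. This stops after at most $t$ steps. The product $F$ of the polynomials used is non-zero, has degree at most $2t^2$, and satisfies $W\lesssim\im\hat F\lesssim W$. Hence $AW\lesssim W$ and $BW\lesssim W$.

We may make $W$ invariant at negligible cost. Indeed, take a basis of $AW$ modulo $AW\cap W$, and equally many vectors of $W$ that are independent modulo $AW\cap W$. Let $T$ interchange these two families and fix a complement of their span containing $AW\cap W$. Replace $A$ by $TA$, and treat $B$ likewise. This preserves invertibility. Now $W$ is invariant, the ranks of $[A,B]$ on $V$ and of $\hat F$ on $V/W$ are negligible, and
\begin{equation}\label{inj}
\dim\hat gW\ge\dim W-d/t-t^Cr\qquad\text{for all non-zero }g\in P.
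\end{equation}

Choose a maximal family $\psi_1,\dots,\psi_l\in G_{2t}^*$ such that the $lt^2$ covectors $\psi_hx^iy^j$, $0\le i,j<t$, have independent restrictions to $W$. Let $U\subset V^*$ be their span, and put $\eta=\dim W-\dim U$. By maximality, Lemma~\ref{lld} applies to the map $P\times G^*_{2t}\to W^*/(U|_W)$. It gives a non-zero $g\in P$ with
$$\dim\hat gW\le\dim U+t^2+\codim G_{2t}^*.$$
By \eqref{inj} we get $\eta\le d/t+t^Cr$.

Let $U_0\subset U$ be spanned by the covectors with $i,j<t-1$. Then $\dim U/U_0\le2d/t$, and on $U_0$ the transposes of $A$ and $B$ raise $i$ and $j$ by one. Replace them on $U|_W$ by the cyclic shifts of $i$ and $j$, and on a complement in $W^*$ by the identity. This shows that $\Delta(W)\le\eta+2d/t$.

Since $U$ restricts injectively to $W$, we can write $V=W\oplus W'$ with $W'\subset U^\perp$. The spaces $W'$, $AW'$ and $BW'$ all lie in $U_0^\perp$. So the off-diagonal blocks $W'\to W$ of $A$ and $B$ take values in $U_0^\perp\cap W$, which has dimension at most $\eta+2d/t$. Deleting these blocks, we get
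$$\Delta(V)\le6d/t+t^Cr+\Delta(V/W).$$

It remains to make $F$ monic. Let $N=4t^2+1$. On $V/W$ replace $A$ by $A-B^N$ and $F$ by $F(x+y^N,y)$. In the invertible case use $AB^{-N}$ and $F(xy^N,y)$ instead. The numbers $Ni+j$ are distinct for distinct monomials $x^iy^j$ of $F$, so the new polynomial is monic up to a unit. It has moderate degree, and its value on the new pair has negligible rank. The rank of the commutator is unchanged, and undoing the substitution multiplies distances by at most $N+1$. Proposition~\ref{curve}, with a sufficiently large moderate $e\ge(N+1)t$, now gives $\Delta(V/W)\le d/t+t^Cr$. This proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem~\ref{rates}}

In the lemmas of this section $k=\C$ and the $A_i$ are self-adjoint. Let $\bar p$ be $p$ with conjugated coefficients. The adjoint of $\hat p$ is given by an expression representing $\bar p$. So for $p\in R_s$ and $w\in G_{2s}$,
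\begin{equation}\label{norm}
\|pw\|^2=\langle p\bar pw,w\rangle=\|\bar pw\|^2.
\end{equation}

Following \cite{EG}, we call $R_sv$ a \emph{ballspace} of radius $s$. We say that it is \emph{regular} if $0\ne v\in G_s$ and there is a set $Z\subset\C^n$ such that, for $p\in R_s$, we have $pv=0$ exactly when $p$ vanishes on $Z$. The first lemma is essentially contained in \cite{EG}.

\begin{lemma}\label{close}
Let $s\ge1$. A regular ballspace $R_sv$ carries simultaneously diagonalisable operators which agree with the $A_i$ on $R_{s-1}v$. Moreover, $\dim(R_sv/R_{s-1}v)\le\frac ns\dim R_sv$.
\end{lemma}

\begin{proof}
Choose a finite $Z_0\subset Z$ such that $pv\mapsto p|_{Z_0}$ is an isomorphism onto $\C^{Z_0}$. The operators of multiplication by the coordinates have the required property.

Fix a monomial order which refines the degree. For $j\le s$, the dimension of $R_jv$ is the number of standard monomials of degree at most $j$ for the ideal of $Z$. A standard monomial $\mu$ of degree $s$ gives $s$ pairs $(i,\mu/x_i^h)$, where $h\ge1$ and $x_i^h$ divides $\mu$. Each pair determines $\mu$, and its second entry is standard. The inequality follows.
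\end{proof}

\begin{lemma}\label{coprime}
Let $n=2$ and $s\ge1$. If $u\in G_{2s}$ is killed by two coprime polynomials $p,q\in R_s$, then $u$ lies in an invariant subspace on which $A_1$ and $A_2$ commute.
\end{lemma}

\begin{proof}
We may assume that $p$ and $q$ are not constant. Their homogenisations have finitely many common zeros in the projective plane. Choose a line which avoids these zeros, and let $l\in R_1$ be its dehomogenised equation. On this line the homogenisations restrict to coprime binary forms, and these generate all binary forms of degree $j=2s-1$. Therefore
$$R_j=lR_{j-1}+pR_{j-\deg p}+qR_{j-\deg q}.$$
So $R_ju=\hat lR_{j-1}u$, and comparing dimensions gives $R_ju=R_{j-1}u$. This space is invariant. It is killed by the commutator because $u\in G_{j+1}$.
\end{proof}

\begin{lemma}\label{newball}
Suppose that there is no non-zero invariant subspace on which the $A_i$ commute. Let $s\ge1$, and let $U\subset V$ be a subspace which meets every regular ballspace of radius $s$ non-trivially. Then $\codim U=O_n(rs^\kappa)$.
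\end{lemma}

\begin{proof}
First let $n=2$. If $v\in G_{2s}$ and the map $R_s\to V/U$, $q\mapsto qv$, were injective, then $R_sv$ would be regular, with $Z=\C^2$, and would meet $U$ trivially. So Lemma~\ref{lld} gives a non-zero $f\in R_s$ and a space $Y_0$ with
$$fG_{2s}\subset U+Y_0,\qquad\dim Y_0\le\dim R_s.$$
For each prime factor $p$ of $f$, apply the same argument to $R_s/(R_s\cap(p))$ and $H_p=\{v\in G_{2s}:pv=0\}$, with $Z$ the zero set of $p$. We get $q_p\in R_s\setminus(p)$ and a space $Y_p$ with
$$q_pH_p\subset U+Y_p,\qquad\dim Y_p\le(s+1)\deg p.$$
The sum $Y$ of $Y_0$ and all the $Y_p$ has dimension $O(s^2)$. By Lemma~\ref{good}, it suffices to show that no non-zero $w\in G_{5s}$ is orthogonal to $U+Y$.

Suppose that $w$ is such a vector. Since $\bar fw\in G_{2s}$, \eqref{norm} gives $fw=0$. Take a divisor of $f$ of least degree which kills $w$, and write it as $ph$ with $p$ prime. Then $u=hw$ is non-zero, lies in $G_{2s}$, and is killed by $p$. Moreover $\bar q_p\bar hhw\in H_p$, so
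$$\|q_pu\|^2=\langle q_p\bar q_p\bar hhw,w\rangle=0.$$
By Lemma~\ref{coprime} this contradicts our assumption.

Now let $n\ge3$, and put $D=(s+3)^{n+1}$. We claim that $R_sv$ is regular for every non-zero $v\in G_D$. Let $Z$ be the common zero set of the elements of $R_s$ which kill $v$, and let $p\in R_s$ vanish on $Z$. Theorem~\ref{kollar} gives $p^mv=0$ with $m\le(s+2)^n$. If $u\in G_{3s}$ and $p^2u=0$, then \eqref{norm} gives first $\bar ppu=0$ and then $pu=0$. Since $(m+1)s\le D$, we can apply this repeatedly and conclude that $pv=0$. This proves the claim.

We construct independent $p_1,p_2,\ldots\in R_s$ as follows. Put
$$H_j=\{v\in G_D:p_1v=\dots=p_jv=0\}.$$
If $H_j\ne0$, then by the claim Lemma~\ref{lld} applies to the map
$$\big(R_s/\operatorname{span}(p_1,\dots,p_j)\big)\times H_j\to V/U.$$
It gives $p_{j+1}$ with $p_{j+1}H_j\subset U+Y_{j+1}$ and $\dim Y_{j+1}\le\dim R_s$. After at most $\dim R_s$ steps we reach $H_j=0$.

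Let $w\in G_{D+s}$ be orthogonal to $U$ and to all the $Y_j$. If $w\in H_j$, then $\bar p_{j+1}w\in H_j$, so \eqref{norm} gives $w\in H_{j+1}$. Thus $w=0$, and
$$\codim U\le(\dim R_s)^2+\codim G_{D+s}=O_n(rs^{n(n+1)}).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rates}]
Suppose first that all $A_i$ are self-adjoint. We may assume that $r=\max\rk[A_i,A_j]\ge1$, and we must find perturbations of rank $O_n(r^{1/\kappa}d^{1-1/\kappa})$. The largest invariant subspace on which the $A_i$ commute has an invariant orthogonal complement. Passing to this complement, we may assume that Lemma~\ref{newball} applies.

Let $s_0$ be the least power of $2$ with $rs_0^\kappa\ge d$. For $s=s_0,s_0/2,\dots,1$ in turn, keep choosing regular ballspaces of radius $s$ which meet the span of all the earlier ones trivially, until none is left. By Lemma~\ref{newball}, after stage $s$ the span has codimension $O_n(rs^\kappa)$. So the ballspaces of radius $s$ have total dimension $O_n(r(2s)^\kappa)$, and the final span has codimension $O_n(r)$.

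Define $B_i$ by Lemma~\ref{close} on each ballspace, and by $0$ on a complement of their direct sum. Then
$$\rk(A_i-B_i)=O_n\Big(r+\sum_srs^{\kappa-1}\Big)=O_n(rs_0^{\kappa-1})=O_n(r^{1/\kappa}d^{1-1/\kappa}).$$

After multiplication by a scalar, a unitary matrix has the form
\begin{equation}\label{cayley}
\gamma(H)=1-2\mathrm i(H+\mathrm i)^{-1}
\end{equation}
with $H$ self-adjoint. Wherever $\gamma$ is defined, $\rk[\gamma(H),X]=\rk[H,X]$ and $\rk(\gamma(H)-\gamma(H'))=\rk(H-H')$. So we may replace each unitary member of the tuple by the corresponding $H$, apply the self-adjoint case, and transform back. If the resulting $H'$ has the eigenvalue $-\mathrm i$, we first change this eigenvalue to $0$. Its multiplicity is at most $\rk(H-H')$, so the distance at most doubles.

For optimality, let $m$ be even, and take an orthonormal basis $e_{i,j}$ with $i,j\in\Z/m$. Put $Ae_{i,j}=e_{i+1,j}$ and $Be_{i,j}=\pm e_{i,j+1}$, with the minus sign exactly when $j=0$ and $0\le i<m/2$. These unitaries are $\delta$-commuting for $\delta=2/m^2$. The matrices $A^{m/2}$ and $B^m$ anticommute, so their commutator has rank $m^2$. If perturbations of rank at most $\rho$ make $A$ and $B$ commute, then this commutator has rank at most $3m\rho$. Hence $\rho/m^2\ge1/(3m)=\sqrt{\delta/18}$.
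\end{proof}

\section{$\Z^3$ is not stable with respect to the rank metric}

We construct a dimension expander together with an almost central element whose eigenspaces are small. An exactly central element of this kind would produce invariant subspaces of intermediate dimension. The idea of playing expansion against an almost central element comes from Ioana's work on permutation stability \cite{Io}.

Let $[m]=\{1,\dots,m\}$. For a family of partial maps $\varphi$ of a set, and a subset $X$, put $\partial X=\bigcup_\varphi\varphi(X)\setminus X$. Bourgain and Yehudayoff \cite{BY} proved that there are constants $g$ and $\alpha>0$ with the following property. For infinitely many $m$ there is a family of $g$ strictly increasing partial maps of $[m]$ such that $|\partial X|\ge\alpha|X|$ whenever $|X|\le m/2$.

Add the inverse maps to the family. Then $|\partial([m]\setminus X)|\le2g|\partial X|$, so after decreasing $\alpha$ we have
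\begin{equation}\label{BY}
|\partial X|\ge\alpha\min(|X|,m-|X|)\qquad\text{for all }X\subset[m].
\end{equation}

The next lemma uses a product similar to the replacement product of Dvir and Wigderson, and the leading-term argument of Dvir and Shpilka. See \cite{DW} for both.

\begin{lemma}\label{expander}
There are absolute constants $h\ge2$ and $\beta>0$ with the following property. For infinitely many $m$ there are $0$--$1$ matrices $T_0=1,T_1,\dots,T_h$ and a permutation matrix $z$, all of size $m^2$, such that over every field
\begin{enumerate}
\item $\rk[z,T_j]\le2m$ for all $j$, and the eigenspaces of $z$ have dimension at most $m$;
\item $\dim\sum_jT_jU\ge\dim U+\beta m^2$ whenever $m^2/3\le\dim U\le2m^2/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Index the basis by $[m]^2$, ordered lexicographically with the first coordinate dominant. Put $z(a,i)=(a,i+1)$ and $\sigma(a,i)=(a,i+a)$, with addition modulo $m$. Consider the partial maps $(a,i)\mapsto(\varphi(a),i)$, together with the restrictions of $\sigma$ to $\{i+a\le m\}$ and to $\{i+a>m\}$. All of them are strictly increasing. Let $T_1,\dots,T_h$ be their matrices, with the basis vectors outside the domain sent to $0$.

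The permutation $z$ has $m$ cycles. It commutes with $\sigma$ and with the maps of the first kind. The domains of the two restrictions of $\sigma$ meet each cycle in an interval. This gives (1).

Let $X\subset[m]^2$ be the set of leading positions of the non-zero vectors of $U$, so that $|X|=\dim U$. By monotonicity, the leading positions of $\sum_jT_jU$ include $X\cup\partial X$. It therefore suffices to bound $\theta=|\partial X|$ from below, and we may assume that $\theta\le\alpha m^2/12$.

Let $I$ be the set of those $i$ for which $X$ contains more than half of $[m]\times\{i\}$, and let $X'=[m]\times I$. By \eqref{BY} we have $|X\triangle X'|\le\theta/\alpha$. Hence $m/4\le|I|\le3m/4$, and
$$\frac{3m^2}{16}\le|I|(m-|I|)=\sum_{a\in[m]}|(I+a)\setminus I|=|\sigma X'\setminus X'|\le\theta+\frac{2\theta}\alpha.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{triples}]
We encode the $T_j$ in two commuting nilpotent matrices, in the spirit of Gelfand and Ponomarev \cite{GP}. Take copies $V_{ij}$, for $i,j\ge0$ with $i+j<h$, and $V_\infty$ of $k^{m^2}$. Their direct sum has dimension $d$, a fixed multiple of $m^2$.

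If $i+j<h-1$, let $X$ and $Y$ map $V_{ij}$ identically onto $V_{i+1,j}$ and $V_{i,j+1}$. If $i+j=h-1$, let them map $V_{ij}$ to $V_\infty$ by $T_{i+1}$ and $T_i$ respectively. Let both vanish on $V_\infty$. Then $X$ and $Y$ are nilpotent and commute. Put
$$A_1=1+X,\qquad A_2=1+Y,\qquad A_3=z\oplus\dots\oplus z.$$
These matrices are invertible, and their commutators have rank $O(m)$.

Let $B_1,B_2,B_3$ commute, and let $\rho=\max_i\rk(A_i-B_i)$, after padding if necessary. We may extend the scalars and assume that $k$ is algebraically closed. For $0\le j\le h$ put
$$N_j=A_3(A_1-1)^j(A_2-1)^{h-j}.$$
This is the projection $\pr$ onto $V_{00}$, followed by $zT_j\colon V_{00}\to V_\infty$. Define $N_j'$ in the same way from the $B_i$. Then $\rk(N_j-N_j')=O(\rho)$.

The spaces $W_0=\im N_0'$ and $W=\sum_j\im N_j'$ are $B_3$-invariant. Both agree with $V_\infty$ up to $O(\rho)$ dimensions. So $\dim W/W_0=O(\rho)$, and the eigenspaces of $B_3$ on $W_0$ have dimension at most $m+O(\rho)$. Multiplying the linear factors of the characteristic polynomial of $B_3$ one at a time, we find a polynomial $p$ with
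$$\dim p(B_3)W_0=m^2/2+O(m+\rho).$$

Let $P=\im p(B_3)$ and $U=\pr(P)$. Since the $N_j'$ commute with $B_3$, we have $N_0'P=p(B_3)W_0$ and $\sum_jN_j'P=p(B_3)W$. Therefore
\begin{align*}
\dim U&=\dim N_0P=\dim p(B_3)W_0+O(\rho),\\
\dim\sum_jT_jU&=\dim\sum_jN_jP\le\dim p(B_3)W+O(\rho)\le\dim U+O(\rho).
\end{align*}
If $m$ is large and $\rho/m^2$ is below a suitable absolute constant, this contradicts Lemma~\ref{expander}(2).
\end{proof}

\section{Self-adjointness and unitarity cannot be preserved}

The product of two commuting positive matrices is positive. A commutator of rank two is enough to reverse this almost completely. A similar change of sign is known for Loewner matrices \cite{BhS}.

\begin{proof}[Proof of Theorem~\ref{type}]
Let $T=\operatorname{diag}(1,\dots,d)$, and put
$$A=T^2,\qquad B=\Big(\frac1{i+j}\Big)_{i,j=1}^d.$$
Both are positive definite, $B$ being the Gram matrix of the functions $e^{-jt}$ in $L^2(0,\infty)$. The entries of $[A,B]$ are $i-j$, so its rank is at most $2$. Let $E$ be the matrix with all entries $1$. The identity $i^2+j^2=(i+j)^2-2ij$ gives
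$$AB+BA=TE+ET-2TBT.$$
Hence $\operatorname{Re}\langle Av,Bv\rangle=-\langle BTv,Tv\rangle<0$ for every non-zero $v$ in the hyperplane $\ker E$.

Let $A',B'$ be commuting self-adjoint matrices such that $A-A'$ and $B-B'$ have rank at most $\rho$. Each of $A'$ and $B'$ has at most $\rho$ non-positive eigenvalues. So the sum $W$ of the joint eigenspaces on which both are positive has codimension at most $2\rho$. We have $\langle A'v,B'v\rangle>0$ for every non-zero $v\in W$. Thus
$$W\cap\ker(A-A')\cap\ker(B-B')\cap\ker E=0,$$
and so $d\le4\rho+1$.

For the unitary statement take $\gamma(A)$ and $\gamma(B)$, with $\gamma$ as in \eqref{cayley}. Suppose that perturbations of rank at most $\rho$ turn them into commuting unitaries. In each of these the eigenvalue $1$ has multiplicity at most $\rho$. Change it to $-1$ and apply $\gamma^{-1}$. We obtain commuting self-adjoint matrices which differ from $A$ and $B$ by rank at most $2\rho$. Hence $d\le8\rho+1$.
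\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} S.~A. Amitsur, \emph{Generalized polynomial identities and pivotal monomials}, Trans. Amer. Math. Soc. 114 (1965), 210--226.
\bibitem{AP} G.~Arzhantseva and L.~P\u aunescu, \emph{Almost commuting permutations are near commuting permutations}, J. Funct. Anal. 269 (2015), 745--757.
\bibitem{Bac} B.~Bachner, \emph{Linear sofic representations of amenable algebras}, arXiv:2602.05039.
\bibitem{BBG} T.~Bauer, G.~Blachar and B.~Greenfeld, \emph{Rank-stability of polynomial equations}, arXiv:2401.04676.
\bibitem{BM} O.~Becker and J.~Mosheiff, \emph{Abelian groups are polynomially stable}, Int. Math. Res. Not. (2021).
\bibitem{BhS} R.~Bhatia and T.~Sano, \emph{Loewner matrices and operator convexity}, Math. Ann. 344 (2009).
\bibitem{BY} J.~Bourgain and A.~Yehudayoff, \emph{Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders}, Geom. Funct. Anal. 23 (2013), 1--41.
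\bibitem{BS} M.~Bre\v sar and P.~\v Semrl, \emph{On locally linearly dependent operators and derivations}, Trans. Amer. Math. Soc. 351 (1999).
\bibitem{Dav} K.~R. Davidson, \emph{Almost commuting Hermitian matrices}, Math. Scand. 56 (1985).
\bibitem{DW} Z.~Dvir and A.~Wigderson, \emph{Monotone expanders: constructions and applications}, Theory Comput. 6 (2010), 291--308.
\bibitem{EG} G.~Elek and \L.~Grabowski, \emph{Almost commuting matrices with respect to the rank metric}, Groups Geom. Dyn. 15 (2021), 1059--1083.
\bibitem{GP} I.~M. Gelfand and V.~A. Ponomarev, \emph{Remarks on the classification of a pair of commuting linear transformations in a finite-dimensional space}, Funct. Anal. Appl. 3 (1969).
\bibitem{GR} L.~Glebsky and L.~M. Rivera, \emph{On low rank perturbation of matrices}, arXiv:0802.3874.
\bibitem{Io} A.~Ioana, \emph{Stability for product groups and property $(\tau)$}, J. Funct. Anal. 279 (2020).
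\bibitem{Kol} J.~Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer. Math. Soc. 1 (1988), 963--975.
\bibitem{Lin} H.~Lin, \emph{Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. 13 (1997).
\bibitem{MS} R.~Meshulam and P.~\v Semrl, \emph{Locally linearly dependent operators}, Pacific J. Math. 203 (2002).
\bibitem{Voi} D.~Voiculescu, \emph{Asymptotically commuting finite rank unitary operators without commuting approximants}, Acta Sci. Math. (Szeged) 45 (1983).
\end{thebibliography}

\end{document}
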